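\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{sit}[thm]{}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\bV}{{\bar V}}
\newcommand{\p}{{\partial}}
\newcommand{\quot}{/\hskip-3pt/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}

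\title[$\C^*$-actions on the affine quadric threefold]{Linearization of $\C^*$-actions on the three-dimensional affine quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics Subject Classification}: 14R20, 14L30, 14E18.\\
\mbox{\hspace{11pt}}{\it Key words}: $\C^*$-action, $\C_+$-action, linearization, affine quadric, loop space}

\begin{document}

\begin{abstract}
We prove that every algebraic $\C^*$-action on the affine quadric threefold $X=\SL_2(\C)$ is conjugate to a linear action. More generally, every connected reductive subgroup of $\Aut(X)$ is conjugate to a subgroup of $\SO_4(\C)$. This is the counterpart for the quadric of the Koras--Russell linearization theorem for $\C^3$.

The proof has to distinguish $X$ from exotic spheres that have a trivial Makar-Limanov invariant and the same cylinder as $X$. We do this by means of the weight filtration on the homology of the space of formal loops in $X$.
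\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

How many $\C^*$-actions does an affine variety carry, up to conjugation? The question is hardest when the automorphism group is large. Among surfaces this means the Gizatullin surfaces. For these, Flenner, Kaliman and Zaidenberg found sufficient conditions for uniqueness \cite{FKZ1} and later settled the smooth case \cite{FKZ2}. Both answers occur. The action on the affine quadric surface is unique up to inversion, while a Danilov--Gizatullin surface of index at least $4$ has several.

In dimension three the landmark is the theorem of Koras and Russell, completed with Kaliman and Makar-Limanov, that $\C^*$-actions on $\C^3$ are linearizable \cite{KR,KKMR}; see \cite{KrRu} for other reductive groups. It does not persist in high dimensions, since the recent counterexample to cancellation \cite{OAI} gives a non-linearizable action on $\C^5$.

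After $\C^3$, the simplest threefold with a huge automorphism group is
$$X=\SL_2(\C)=\{x_1x_4-x_2x_3=1\}\subseteq\A^4 .$$
Like $\C^3$ it is factorial and has wild automorphisms \cite{LV}, and no generators of $\Aut(X)$ are known. Bisi, Furter and Lamy linearized the finite subgroups of the \emph{tame} automorphism group of $X$ \cite{BFL}. Our results concern the full group.

\begin{thm}\label{main}
Every effective algebraic $\C^*$-action on $X$ is conjugate in $\Aut(X)$ to exactly one of the actions
$$\lambda.x=(\lambda^ax_1,\lambda^bx_2,\lambda^{-b}x_3,\lambda^{-a}x_4),\qquad a\ge b\ge0,\quad\gcd(a,b)=1.$$
\end{thm}

\begin{thm}\label{red}
Every connected reductive algebraic subgroup of $\Aut(X)$ is conjugate to a subgroup of $\SO_4(\C)$. In particular, all maximal tori of $\Aut(X)$ are conjugate.
\end{thm}

\begin{cor}\label{susp}
The threefold $xy=f(z,w)$ is isomorphic to $X$ if and only if $f=zw-1$ in suitable coordinates of the plane.
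\end{cor}

Disconnected groups are not treated here.

For $\C^3$, the last competitors were eliminated by the Makar-Limanov invariant. This is impossible for $X$. Dubouloz and Finston \cite{DF} observed that all nontrivial principal $\C_+$-bundles over $\A^2\setminus\{0\}$ are diffeomorphic to $X$, have a trivial Makar-Limanov invariant, and have the same cylinder as $X$. They distinguished some of them from $X$ by showing that their volume form is exact. This test does not exclude, for instance, the $\C^*$-threefold $xy=z^2w-z-1$. Casals and Murphy \cite{CM} showed that the bundles $xy=z^kw-1$, $k\ge2$, are not even symplectomorphic to $X$, which suggests looking for an invariant akin to symplectic cohomology.

We use the renormalized Borel--Moore homology of $X(\C((t)))$. Formal loop spaces were studied by Kapranov and Vasserot \cite{KV}, and Budur \cite{Bu} has recently developed their homology, for all smooth affine varieties, as an algebraic counterpart of Floer theory. We need only its additive structure and its weights. Since $X$ is a group, these can be defined directly. A $\C^*$-action gives a new exhaustion of the loop space, and we compare the homology computed from it with the standard answer. No symplectic topology enters the proofs.

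Section 1 sets up this invariant. Section 2 treats actions with a fixed point. There $X$ has an equation $xy=f(z,w)$ with $\{f=0\}\cong\C^*$, and the invariant determines the Puiseux pairs of this curve at infinity; no classification of embeddings $\C^*\hookrightarrow\C^2$ is used. Section 3 treats actions without fixed points, by means of a $\C_+$-action normalized by $\C^*$. In Section 4 we deduce the results above, using the uniqueness theorem of \cite{FKZ1} to pass to larger tori.

\section{The loop space of the quadric}

We let $A=\C[X]$. This is a factorial ring with constant units, and $X$ is homotopy equivalent to $S^3$. The bi-invariant volume form $\omega$ is not exact. It is unique up to a constant factor, so every connected algebraic group acting on $X$ preserves it. Constant factors in $\omega$ will be ignored.

\subsection{Cylinders and cells}

\begin{sit}
Put $K=\C((t))$, $\cO=\C[[t]]$, and $|a|=2^{-\ord a}$ for $a\in\bar K$. The set $X(K)$ is the union of the reduced schemes $X_N=\{|x_1|,\dots,|x_4|\le2^N\}$. For $n\ge1$ let $G_n$ be the kernel of $\SL_2(\cO)\to\SL_2(\cO/t^n)$. The quotient $X_N/G_n$ is a principal $\SL_2(\cO/t^n)$-bundle over a Schubert variety in the affine Grassmannian, and $X_N\to X_N/G_n$ is Zariski locally trivial, see \cite{BL}.

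A \emph{cylinder} is the preimage $B$ of a locally closed subset of some $X_N/G_n$. Every locally closed subset of $X_N$ defined by finitely many Laurent coefficients of regular functions on $X$ is a cylinder. We put
$$\dim B=\dim(B/G_n)-3n,\qquad H_j(B)=\Big(\bigoplus_i\Gr^W_{j+6n}H^i_c(B/G_n,\Q)\Big)^\vee ,$$
and grade $H_j(B)$ by the parity of $i$. Thus $j$ is a weight, not a degree. These definitions do not depend on $n$. A closed subcylinder $B'\subseteq B$ gives an exact triangle
\begin{equation}\label{tri}
H_j(B')\to H_j(B)\to H_j(B\setminus B')\to H_j(B')[1].
\end{equation}
The Laurent polynomial $E(B)=\sum_j\chi(H_j(B))\,q^{j/2}$ is the motivic integral $\int_B|\omega|$, evaluated in virtual Poincar\'e polynomials with $E(\A^1)=q$. So it can be computed by change of variables \cite{DL,Se}. Our invariant is
$$\HH_j=\varinjlim_BH_j(B),$$
the limit being taken over all closed cylinders.
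\end{sit}

\begin{defi}
A cylinder is a \emph{cell} if, as a reduced scheme, it is the limit of a tower of affine space bundles over a smooth connected variety $S$ with $\dim S\le3$. A cylinder is \emph{$\delta$-thick} if it has a finite filtration by closed subcylinders whose successive differences are disjoint unions of cells of dimension $\ge\delta$.
\end{defi}

\begin{lem}\label{thick}
\begin{enumerate}[(a)]
\item A cell $B$ over $S$ has $E(B)=E(S)\,q^{\dim B-\dim S}$. If a tangent space of $B$ is an $\cO$-lattice $\Lambda$ with $\omega(\bigwedge^3\Lambda)=t^{-\delta}\cO$, then $\dim B=\delta$.
\item If $B$ is $\delta$-thick, then $H_j(B)=0$ for $j<2\delta-6$.
\item Let $B_0\subseteq B_1\subseteq\dots$ be closed cylinders, cofinal among all of them. If $B_N\setminus B_{N-1}$ is $\delta_N$-thick with $\delta_N\to\infty$, then the $\HH_j$ are finite dimensional and, coefficientwise,
$$Z:=\sum_j\chi(\HH_j)\,q^{j/2}=\lim_NE(B_N).$$
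\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be a cell. Locally $B/G_n$ is a retract of the formally smooth scheme $B$, so it is smooth. Its tangent space at the class of $\gamma$ is $\Lambda/t^n\gamma\,\mathfrak{sl}_2(\cO)$, which gives the dimension. The map $B\to B/G_n$ factors through a finite stage $S'$ of the tower. The induced map $H^*(B/G_n)\to H^*(S')=H^*(S)$ is bijective, because both sides compute the \'etale cohomology of $B$. The weights of $H^*(S)$ are at most $6$. Poincar\'e duality now yields (a), and (b) for cells. The rest follows from \eqref{tri}.
\end{proof}

\begin{sit}\label{kras}
Most of our cells will be given by parameters ranging over sets $t^k\cO$ or $t^k\cO^\times$, possibly with some inequalities between their leading coefficients. In each case the parametrization is an isomorphism of reduced schemes. Indeed, the parameters are recovered from regular functions by dividing by series of constant order, by Hensel's lemma, or by extracting a root whose conjugates give disjoint sets.

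We also use the following form of Krasner's lemma. Consider a disc in $\bar K$ centered at the value of a Puiseux series at a point $z\in K$ with $|z|\ne1$. The disc meets $K$ if and only if the sum $\psi$ of the terms that are not absorbed by its radius lies in $K$. In that case its trace on $K$ is a coset $\psi+t^k\cO$.
\end{sit}

\subsection{Degenerations to cones}

\begin{sit}\label{cone}
Let $R$ be a finitely generated, positively graded domain, let $\cX=\Spec R$ with vertex $0$, and let $c\in R$ be homogeneous of positive degree. We assume that
\begin{itemize}
\item $c:\cX\setminus\{0\}\to\A^1$ is smooth and $c^{-1}(1)\cong X$;
\item $\omega$ extends to a nowhere vanishing relative volume form on $\cX\setminus\{0\}$, homogeneous of degree $\ell>0$.
\end{itemize}
Put $X_0=c^{-1}(0)$. A \emph{sector} is a pair $(\theta,F)$, where $\theta\in\Q_{>0}$ and $F$ is a component of the fixed locus of $e^{2\pi i\theta}$ in $X_0\setminus\{0\}$. Let $e^{2\pi ia_k}$, $0<a_k<1$, be the eigenvalues of $e^{2\pi i\theta}$ on the conormal space of $F$ in $X_0$, and put
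$$a(\theta,F)=\ell\theta+\sum_k(1-a_k).$$
\end{sit}

The next computation is the twisted arc formula of \cite{Ya}, applied at infinity. Its consequence (b) is an algebraic analogue of McLean's relation between Reeb orbits and discrepancies \cite{Mc}.

\begin{prop}\label{Z}
\begin{enumerate}[(a)]
\item We have $\HH_j=0$ for $j<-4$, and $Z=-q^{-2}-q^{-1}$.
\item If $X_0$ in \ref{cone} is normal, then it has a terminal singularity.
\end{enumerate}
\end{prop}

\begin{proof}
For $\gamma\in X(K)$ let $\theta\ge0$ be minimal such that $t^\theta.\gamma$ is an integral point of $\cX$ over $\bar K$. The values of $\theta$ form a discrete set. Its sublevel sets are cofinal closed cylinders, and the first of them is $X(\cO)$.

For $\theta>0$ the points $t^\theta.\gamma$ are exactly the Galois equivariant arcs in $\cX\setminus\{0\}$ along which $c=t^{\theta\deg c}$. Such an arc is centered on $F$ for some sector $(\theta,F)$. By smoothness, the arcs centered on $F$ form a tower of affine space bundles over $F$. In equivariant local coordinates, the normal coordinates range over $t^{a_k}\cO$. So we obtain a cell of dimension $\ell\theta-\sum a_k$, and Lemma \ref{thick} gives
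\begin{equation}\label{sec}
Z=1-q^{-2}+\sum_{(\theta,F)}E(F)\,q^{a(\theta,F)-3}.
\end{equation}

Apply this to $\cX=\{x_1x_4-x_2x_3=c^2\}$. Here $\ell=2$, the number $\theta$ is a positive integer, and $E(F)=(q-1)(q+1)^2$. The sum in \eqref{sec} equals $-1-q^{-1}$. The cells have dimension $2\theta\ge2$, and $X(\cO)$ has only the weights $0$ and $-4$. This proves (a).

In general $E(F)=(q-1)E(F/\C^*)$ with $F/\C^*$ a projective orbifold, so $E(F)$ has constant term $-1$. Hence the lowest terms in the sum cannot cancel, and (a) forces $\min a(\theta,F)=2$. The weighted blowup of the vertex of $X_0$ is toroidal. The log discrepancies over $X_0$ of its exceptional toric divisors are of the form $a(\theta,F)$ plus a non-negative integer. So every divisor over the vertex has log discrepancy at least $2$, which is (b).
\end{proof}

\section{Actions with a fixed point}

In this section we fix an effective $\C^*$-action on $X$ that has a fixed point. It defines a grading $A=\bigoplus A_k$, whose degrees we call weights of the action.

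\subsection{Reduction to a plane curve}

\begin{lem}\label{pres}
We have $A_0=\C[z,w]$ and $A=A_0[x,y]/(xy-f)$, where $x,y$ have weights $1,-1$ and $f\in A_0$. The curve $C=\{f=0\}\subseteq\A^2$ is the fixed point set and is isomorphic to $\C^*$. Moreover $\omega=\frac{dx}{x}\wedge dz\wedge dw$, and $w\,dz$ is not exact on $C$.
\end{lem}

\begin{proof}
Since $\omega$ is invariant, the tangent weights at a fixed point have sum zero. So the fixed point set has dimension at most $1$. By Smith theory its Euler characteristic is $0$ and its total Betti number is at most $2$. Hence it is a curve $C\cong\C^*$, and the tangent weights are $1,-1,0$.

The common zero set of the elements of positive weight is a line bundle over $C$, so it is an irreducible surface. Its equation $x$ has weight $1$ and divides all elements of positive weight. Similarly we find $y$, and the presentation follows. As $A[1/x]=A_0[x^{\pm1}]$, the surface $\Spec A_0$ is smooth and factorial with constant units. It is covered by images of affine lines in $X$, so its logarithmic Kodaira dimension is $-\infty$. By the Miyanishi--Sugie--Fujita characterization it is $\A^2$, see \cite{Mi}.

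If $w\,dz$ were exact on $C$, then $dz\wedge dw=d(f\beta)$ for a polynomial $1$-form $\beta$. Then $\omega=-d(y\,dx\wedge\beta)$ would be exact.
\end{proof}

Our aim is the following result.

\begin{thm}\label{fixed}
In suitable coordinates of $\Spec A_0$ we have $f=zw-1$.
\end{thm}

\begin{sit}\label{pui}
Let $d=\deg f$. After a linear change of coordinates, $f$ is monic of degree $d$ in $w$ and contains the monomial $z^d$. Write $f=\prod_\nu(w-w_\nu(z))$ with Puiseux series $w_\nu$ in descending powers of $z$, all of degree $1$. They fall into two conjugacy classes, of sizes $d_1$ and $d_2$, corresponding to the two branches of $C$ at infinity.

Let $\kappa_1>\dots>\kappa_h$ be the characteristic exponents of the $i$th branch; we suppress the index $i$. Let $e_j$ be the common denominator of $\kappa_1,\dots,\kappa_j$, so that $e_0=1$ and $e_h=d_i$. Put
$$p_j=e_j/e_{j-1}\ge2,\qquad\alpha_j=1+\kappa_j\neq 0,\qquad a_j=e_j\alpha_j .$$
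The integer $a_j$ is prime to $p_j$. For $\nu\ne\mu$ put $\alpha_{\nu\mu}=1+\deg(w_\nu-w_\mu)$. By the Hurwitz formula for $z:C\to\A^1$, the discriminant of $f$ has degree $d$. Hence, summing over ordered pairs,
\begin{equation}\label{hur}
\sum_{\nu\ne\mu}\alpha_{\nu\mu}=d^2 .
\end{equation}
Let $\rho_i$ be the coefficient of $z^{-1}$ in the $i$th branch. By Lemma \ref{pres} and the residue theorem,
\begin{equation}\label{res}
d_1\rho_1=-d_2\rho_2\ne0 .
\end{equation}
\end{sit}

\subsection{An exhaustion of the loop space}

\begin{sit}\label{strata}
Consider the cofinal closed cylinders
$$B_N=\{|z|,|w|\le2^N,\ |x|,|y|\le2^{dN}\},\qquad B_0=X(\cO).$$
Note that $|z|,|w|\le2^N$ implies $|f|\le2^{dN}$. For $n\ge1$ the difference $B_n\setminus B_{n-1}$ is stratified by the following sets.
\begin{enumerate}[(a)]
\item The sets $\{|z|,|w|\le2^{n-1},\ |x|=2^k\}$ for $d(n-1)<k\le dn$, and the same with $y$ in place of $x$. They are cells of dimension $2n-2$.
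\item The sets $\{|z|<|w|=2^n,\ \ord x=k\}$. Here $|f|=2^{dn}$, and they are cells of dimension $2n-1$.
\item The set $\Omega_n=B_n\cap\{|z|=2^n\}$.
\end{enumerate}
We filter $\Omega_n=\Omega_{n,-n}$ by the closed subsets
$$\Omega_{n,j}=\{\ord(w-w_\nu(z))>j-1\ \text{ for some }\nu\},\qquad j\ge-n.$$
\end{sit}

\begin{lem}\label{omega}
\begin{enumerate}[(a)]
\item $\Omega_{n,j}\setminus\Omega_{n,j+1}$ is a disjoint union of cells of dimension $n-j$.
\item If $n(1-\alpha_{\nu\mu})\le j-1$ for all $\nu\ne\mu$, then $\Omega_{n,j}$ is $(n-j)$-thick.
\end{enumerate}
\end{lem}

\begin{proof}
By \ref{kras}, $\Omega_{n,j}$ is a disjoint union of closed sets of the form $w\in\psi(z)+t^j\cO$, where $\psi$ is a truncation of some $w_\nu$. Removing $\Omega_{n,j+1}$ excludes finitely many values of the coefficient of $t^j$ in $w-\psi$. On what remains, $\ord f$ is constant. Fixing $\ord x$, we get cells with parameters $x$, $w-\psi$ and a root of $z$. This proves (a).

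In (b) each of these discs contains a single root $w_\nu$, which therefore lies in $K$. The polynomial $f$ maps the disc isomorphically onto a disc $\{|f|\le r\}$, and $r\le M:=2^{dn}$. The set $\{|x|,|y|\le M,\ |xy|\le r\}$ is stratified by
$$\{|x|\le r/M,\ |y|\le M\}\quad\text{and}\quad\{|x|=u,\ |y|\le r/u\},\quad r/M<u\le M.$$
Since $\omega=dx\wedge dy\wedge dz/f_w$ and $|f_w|=2^jr$, these sets give cells of dimension $n-j$.
\end{proof}

\begin{sit}
Let $B$ be the preimage in $B_N$ of a set $D$ in the $(z,w)$-plane. Counting the possible values of $\ord x$ gives
\begin{equation}\label{vol}
E(B)=(1-q^{-1})\int_D(2dN+1+\ord f).
\end{equation}
To evaluate such integrals we interpolate the powers of $q$ linearly:
$$\langle s\rangle=(1-\{s\})\,q^{\lfloor s\rfloor}+\{s\}\,q^{\lfloor s\rfloor+1},\qquad\langle-\infty\rangle=0 .$$
Then $\int_{-\infty}^sq^{\lfloor s'\rfloor}ds'=\langle s\rangle/(q-1)$.

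On $\{|w|\le|z|=2^n\}$ let $m_i(s)$ be the number of roots in the $i$th branch with $|w-w_\nu|<2^{s-n}$. Put $\alpha_0=2$ and $\alpha_{h+1}=-\infty$, and let $s\notin\Z$ satisfy $n\alpha_{j+1}<s<n\alpha_j$. By \ref{kras}, $m_i(s)$ vanishes identically unless $e_j\mid n$. If $e_j\mid n$, it equals $d_i/e_j$ on a set of volume $(1-q^{-1})q^{\lfloor s\rfloor}$, parametrized by $z^{1/e_j}$ and a disc, and vanishes elsewhere. So for $s_0\le2n$,
\begin{multline}\label{int}
\int_{|w|\le|z|=2^n}\int_{-\infty}^{s_0}m_i(s)\,ds\\
=q^{-1}\sum_{j\ge0,\ e_j\mid n}\frac{d_i}{e_j}\Big(\langle\min(s_0,n\alpha_j)\rangle-\langle\min(s_0,n\alpha_{j+1})\rangle\Big).
\end{multline}
\end{sit}

\subsection{The characteristic exponents}

\begin{prop}\label{pos}
We have $\alpha_{\nu\mu}>0$ for all $\nu\ne\mu$.
\end{prop}

\begin{proof}
Suppose first that $\alpha_h<0$ for one branch, say the first. We show that this produces homology of very negative weight. The tool is the regular function
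$$\sigma=\Res_t(w\,dz):X(K)\to\C .$$

We have $\Omega_{n,n+1}=\Delta_{1,n}\sqcup\Delta_{2,n}$, where $\Delta_{i,n}$ is the part near the $i$th branch. On $\Delta_{i,n}$ we have $w\in\psi(z)+t^{n+1}\cO$, where $\psi$ is the truncation after the term $\rho_iz^{-1}$. Hence $\sigma=-n\rho_i$ on $\Delta_{i,n}$. By \eqref{res} these values are distinct for distinct pairs $(i,n)$.

The other strata of $B_N$ are $X(\cO)$, the cells \ref{strata}(a,b), and the cells of Lemma \ref{omega}(a) with $j\le n$. Call them \emph{good}. They have dimension $\ge0$, and we claim that the level sets of $\sigma$ on them are $(-1)$-thick. Stratify further by $\max(|z|,|w|,1)$. Where $z,w\in\cO$ we have $\sigma=0$. Where $|w|\le|z|=2^l$ with $l\ge1$, the function $\sigma$ is affine, with invertible slope, in the coefficient of $t^l$ in $w$ (or in $w-\psi$). This coefficient is one of the parameters of the cell, so the level sets are cells of one dimension less. The case $|z|<|w|$ is symmetric, and the claim follows. Thus, for $j<-8$, the group $H_j$ vanishes on every good stratum, on its level sets, and on the complement of finitely many of them.

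Fix a large multiple $n$ of $d_1$. On $\Delta_{1,n}$ we have $\ord f={\rm const}+\int_{-\infty}^0m_1(s)\,ds$. By \eqref{vol} and \eqref{int}, the lowest term of $E(\Delta_{1,n})$ is
$$(p_h-1)\,q^{n\alpha_h-2}.$$
Put $j=2n\alpha_h-4<-8$ and $L=\sigma^{-1}(-n\rho_1)$. Then $H_j(B_n\cap L)\ne0$, since its Euler characteristic is $p_h-1$. For $N\ge n$ the set $(B_N\setminus B_n)\cap L$ meets only good strata, so $H_j(B_n\cap L)\cong H_j(B_N\cap L)$. Let $\Lambda$ be the finite set of values of $\sigma$ on the sets $\Delta_{i,l}$ with $l\le N$. The set $B_N\setminus\sigma^{-1}(\Lambda)$ also meets only good strata, so
$$H_j(B_N)\cong\bigoplus_{b\in\Lambda}H_j(B_N\cap\sigma^{-1}(b)).$$
Therefore $H_j(B_n\cap L)$ injects into $\HH_j$, contrary to Proposition \ref{Z}(a).

So all $\alpha_j$ are positive. For roots in different branches, $\alpha_{\nu\mu}\ge0$ because $\rho_1\ne\rho_2$. Suppose that equality holds for some pair. Then the two branches agree in all terms of degree $>-1$, and these include all the characteristic terms. Hence $d_1=d_2$, and the sum in \eqref{hur} is $4\Sigma$, where $\Sigma$ is the sum over pairs in the first branch. This gives $\Sigma=d_1^2$. On the other hand, the monodromy multiplies the Vandermonde determinant of the first branch by the sign of a $d_1$-cycle. So $\Sigma\equiv d_1-1\pmod2$, a contradiction.
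\end{proof}

\begin{prop}\label{ams}
For both branches, $a_j=p_j+1$ for all $j$.
\end{prop}

\begin{proof}
Choose $0<\varepsilon<\min(1,\min\alpha_{\nu\mu})$. For large $n$, Lemma \ref{omega}(b) applies with $j=\lceil(1-\varepsilon)n\rceil$. So $B_n\setminus B_{n-1}$ is $(\varepsilon n-1)$-thick, and $Z=\lim E(B_N)$.

We compute this limit from \eqref{vol}. The constant $2dN+1$ contributes a multiple of $q^{2N-1}$, which tends to $0$. Since $C$ is smooth,
$$(1-q^{-1})\int_{\cO^2}\ord f=E(C)\,q^{-2}=(q-1)\,q^{-2}.$$
The shell $\max(|z|,|w|)=2^n$ has volume $q^{2n}-q^{2n-2}$. On it $\ord f=-dn$ if $|w|>|z|$, and otherwise $\ord f=-dn+\int_{-\infty}^{2n}(m_1+m_2)\,ds$. Put $S(\beta)=\sum_{k\ge1}\langle k\beta\rangle$ and
$$P=\sum_{i=1,2}\ \sum_{j\ge1}\frac{d_i}{e_j}\Big(p_j\,S(a_j/p_j)-S(a_j)\Big).$$
By \eqref{int}, the sum of the integrals of $\ord f$ over all shells is
$$\sum_{n\ge1}\big(dq^{2n-1}-dn(q^{2n}-q^{2n-2})\big)-q^{-1}P=\frac d{1-q}-q^{-1}P .$$
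Hence $Z=(q-1)q^{-2}-dq^{-1}+(1-q)q^{-2}P$. Comparing with Proposition \ref{Z}(a) we obtain
\begin{equation}\label{P}
P=(d-2)\,\frac q{1-q}.
\end{equation}

The series $S(\beta)$ has a positive constant term if $\beta<1$, and none otherwise. As $P$ has no constant term, $a_j\ge p_j$ for all $j$. By coprimality $a_j\ge p_j+1$. The coefficients of $S(\beta)$ have mean value $1/\beta$, so \eqref{P} also gives
$$d-2=\sum_{i,j}\frac{d_i}{e_j}\cdot\frac{p_j^2-1}{a_j}\le\sum_{i,j}\frac{d_i}{e_j}(p_j-1)=(d_1-1)+(d_2-1).$$
The two ends are equal, so $a_j=p_j+1$ throughout.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By Proposition \ref{ams}, the pairs in the $i$th branch contribute
$$d_i^2\sum_j\frac{(p_j-1)a_j}{e_j^2}=d_i^2\sum_j\big(e_{j-1}^{-2}-e_j^{-2}\big)=d_i^2-1$$
to \eqref{hur}. Consequently
\begin{equation}\label{cross}
\sum\deg(w_\nu-w_\mu)=1,
\end{equation}
where $\nu$ runs over the first branch and $\mu$ over the second.

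All of this holds for every choice of polynomial coordinates on the plane. The number $d_i$ is the pole order of a general linear form on the $i$th branch. Choose the coordinates so that $(d_1,d_2)$ is lexicographically minimal, and let $\lambda_iz$ be the leading term of the $i$th branch.

If $d_i>1$ then $\kappa_1=1/p_1$. So $l=w-\lambda_iz$ has leading term $bz^{1/p_1}$ on that branch, and the coordinates $(z-(l/b)^{p_1},\,l)$ lower $d_i$. Hence $d_1=1$.

Suppose that $\lambda_1=\lambda_2$. Then $d_2>1$ by \eqref{cross}. The same substitution lowers $d_2$, and it keeps $d_1=1$ because $l$ is bounded on the first branch. This contradicts minimality. So $\lambda_1\ne\lambda_2$, and \eqref{cross} reads $d_1d_2=1$. Thus $C$ is a smooth conic with two points at infinity.
\end{proof}

\section{Actions without fixed points}

We now fix an effective $\C^*$-action without fixed points. Then $A$ has elements of both positive and negative weight, and $V=\Spec A_0$ is a geometric quotient of $X$. The notation of Section 2 is no longer in force.

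\subsection{Homogeneous $\C_+$-actions}

We use standard facts on locally nilpotent derivations, see \cite{Fr}. The leading homogeneous part of such a derivation is again locally nilpotent. So $A$ has a nonzero homogeneous locally nilpotent derivation $\p$, and we always take it to be irreducible, that is, without divisorial zeros.

\begin{lem}\label{ker}
We have $\ker\p=\C[f,g]$, where $f,g$ are homogeneous of coprime nonzero weights $m,n$. Moreover $i_\p\omega=df\wedge dg$.
\end{lem}

\begin{proof}
The kernel is a finitely generated, graded, factorially closed subring of dimension $2$. Let $\pi:X\to Y=\Spec\ker\p$. Primes of the kernel stay prime in $A$, so $\pi$ contracts no divisor and is smooth in codimension $1$. A nontrivial $\C_+$-orbit cannot be $\C^*$-stable, since it would then contain a fixed point. Hence $\C^*$ fixes no curve of $Y$ pointwise, and the action on $Y$ is elliptic or hyperbolic.

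In the elliptic case, the preimage of the vertex has codimension at least $2$ and the general fiber of $\pi$ is connected. So the complement of the vertex is simply connected. By Mumford's theorem \cite{Mu}, $Y$ is smooth, and hence is a plane with a linear action.

In the hyperbolic case the weight zero part of the kernel is a polynomial ring $\C[z]$, and every homogeneous prime divides some $z-b$. The free abelian group on the homogeneous primes, modulo the divisors of the elements $z-b$, is identified by the weight with a copy of $\Z$. So exactly one $z-b$ is reducible, and it has two prime factors $f,g$. They generate the kernel.

The forms $i_\p\omega$ and $df\wedge dg$ are proportional and have no divisorial zeros, so they agree up to a constant. Thus $\p$ has weight $m+n$. The roots of unity of order $\gcd(m,n)$ then act on the general fiber of $\pi$ by translations, hence trivially. So $\gcd(m,n)=1$.
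\end{proof}

\begin{sit}\label{charts}
The preimage under $\pi=(f,g)$ of a $\C^*$-orbit in $\A^2\setminus\{0\}$ is a reduced irreducible surface. So the fiber over a point of this orbit is a reduced union of free $\C_+$-orbits, permuted transitively by the stabilizer of the point. In particular $\pi$ is a principal bundle over $\{fg\ne0\}$. Choosing a homogeneous slice $\tau$ and putting $\zeta=fg\tau$, we get
$$A[1/fg]=\C[f^{\pm1},g^{\pm1},\zeta],\qquad\omega=\frac{df}f\wedge\frac{dg}g\wedge d\zeta,$$
where $\zeta$ has weight $0$.

To describe $\{g\ne0\}$, pass to the \'etale cover $\gamma^n=g$ and put $s=f\gamma^{-m}$. Deleting all components of $\{s=0\}$ but one leaves a trivial $\C_+$-bundle. It has coordinates $(\gamma^{\pm1},s,\eta)$, where
$$\zeta=\varphi(s)+s\eta,\qquad\varphi\in\C[s^{-1}].$$
Since $X$ is separated, different components give different $\varphi$. So the components correspond to the distinct conjugates $\varphi_1,\dots,\varphi_d$ of $\varphi$ under $s\mapsto\epsilon s$, $\epsilon^n=1$. In the same way, the divisor $\{g=0\}$ gives conjugates $\psi_1,\dots,\psi_{d'}$.

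Inverting the action if necessary, we assume that $m>0$, and we put $p=s^{|n|}$. We call $\p$ \emph{hyperbolic} if $n<0$ and \emph{elliptic} if $n>0$. Then
\begin{align*}
&p=f^{|n|}g^m,&&\varphi\in\C[p^{-1/|n|}],&&\psi\in\C[p^{-1/m}]&&\text{in the hyperbolic case},\\
&p=f^n/g^m,&&\varphi\in\C[p^{-1/n}],&&\psi\in\C[p^{1/m}]&&\text{in the elliptic case}.
\end{align*}
We are free to add a Laurent polynomial in $p$ to $\zeta$.

The fiber $\pi^{-1}(0)$ is empty. Indeed, the image of $\{f=0\}$ in $V$ is an irreducible curve. Its part $\{g\neq0\}$ is the image of an affine line, so it is closed and equals the whole curve.
\end{sit}

\begin{lem}\label{const}
If $\varphi$ and $\psi$ are constant, the action is linearizable.
\end{lem}

\begin{proof}
Here $\pi$ is a principal bundle over $\A^2\setminus\{0\}$. The functions $u=(\zeta-\varphi)/f$ and $v=(\zeta-\psi)/g$ are regular and homogeneous, and $gv-fu=\varphi-\psi$. This constant is nonzero, since otherwise the bundle would be trivial and $X$ would not be affine. So $(f,g,u,v)$ is a morphism of principal bundles onto a smooth quadric, hence an isomorphism.
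\end{proof}

\subsection{The hyperbolic case}

\begin{prop}\label{hyp}
If there is a hyperbolic $\p$, the action is linearizable.
\end{prop}

\begin{proof}
Degrees are taken in $1/p$. Let $r$ be the larger of the degrees of $\varphi$ and $\psi$. If some $\varphi_i$ and $\psi_j$ have the same term of degree $r>0$, then $r\in\Z$ because $\gcd(m,n)=1$. We can then lower $r$ by changing $\zeta$. If we reach $r=0$, Lemma \ref{const} applies. So assume that $r>0$ and that all $\varphi_i-\psi_j$ have degree exactly $r$. We show that $\HH_{-4}=0$, which contradicts Proposition \ref{Z}(a).

Put
$$b=dr-\sum_{i\ge2}\deg(\varphi_1-\varphi_i)>0,\qquad a=1+|n|b>1,$$
$$U=f^{-a}p^{dr}\prod_i(\zeta-\varphi_i).$$
A power of $U$ is a rational function of order $0$ along both $\{f=0\}$ and $\{g=0\}$, so it lies in $A$. Define $a'$ and $U'$ symmetrically, using the $\psi_j$. Every closed cylinder is contained in a closed set
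$$B=\{|f|,|g|\le2^M,\ |U|,|U'|\le2^N\},$$
with $N$ as large as we like compared with $M$. By Lemma \ref{thick}(b) it suffices to show that $B$ is a $2$-thick cylinder.

The differences of the $d+d'$ roots $\varphi_i,\psi_j$ are nonconstant. So we can fix $L>0$ such that their mutual distances exceed $2^4$ when $|p|\le2^{-L}$. If moreover $|\zeta-\varphi_i|\le2^4$, then
\begin{equation}\label{near}
|U|=|\zeta-\varphi_i|\,|g|^{mb}/|f|,\qquad|U'|=|g|^{-a'}.
\end{equation}

When $|p|<1$, every $\zeta$ has distance at least $|p|^{-r}$ either from all $\varphi_i$ or from all $\psi_j$. So $|U|\ge|f|^{-a}$ or $|U'|\ge|g|^{-a'}$. Hence the closed subsets
$$D=B\cap\{|f|<2^{-N/a}\},\qquad D'=B\cap\{|g|<2^{-N/a'}\}$$
are disjoint for large $N$. Stratify $D$ by $\ord g$, stratify $D'$ by $\ord f$, and stratify the rest of $B$ by both orders. There are finitely many strata.

In a stratum of $D$ consider the closed subset
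\begin{equation}\label{axis}
|f|\le2^{4-N}|g|^{mb}.
\end{equation}
Since $a>1$, for large $N$ this inequality by itself implies $|f|<2^{-N/a}$ and $|p|\le2^{-L}$. By \eqref{near}, the remaining conditions then reduce to $|\zeta-\varphi_i|/|f|\le2^N|g|^{-mb}$ for some $i$. By \ref{kras} the root $\varphi_i$ must be defined over $K$, and whether it is depends only on $\ord g$. So the subset is empty or a cell. Its parameters are a root of $g$, the function $f$, and the chart coordinate $(\zeta-\varphi_i)/f$; the last is recovered from $U$ by Hensel's lemma. The last two parameters range over discs whose radii have product $2^4$. As $\omega=\frac{dg}{g}\wedge df\wedge d\frac{\zeta-\varphi_i}f$, the cell has dimension at least $2$. We treat $D'$ in the same way.

What remains splits into finitely many strata on which $\ord f$ and $\ord g$ are both fixed. Those with $|p|>2^{-L}$ form a finite set independent of $N$. On each of them, for large $N$, the conditions on $\zeta$ define a single disc centered at $0$ of radius at least $2^4$. If $|p|\le2^{-L}$, the conditions define disjoint discs centered at roots, with radii depending only on the stratum. A radius smaller than $2^4$ would imply \eqref{axis} or its analogue for $D'$, and these loci have been removed. By \ref{kras} all these strata are disjoint unions of cells of dimension at least $4$. Each of the finitely many cells is bounded, so $B$ is a $2$-thick cylinder.
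\end{proof}

\subsection{The elliptic case}

From now on we assume that no $\p$ is hyperbolic. After inverting the action if necessary, we choose $\p$ with $m,n>0$ and with $m+n$ minimal.

\begin{lem}\label{normal}
After possibly exchanging $f$ and $g$ and changing $\zeta$, we have $\psi=0$, and either $\varphi$ is constant or
\begin{equation}\label{phi}
\varphi=\sum_{j=0}^rb_jp^{-j/d},\qquad b_r\ne0,\quad d\ge2,\quad\gcd(r,d)=1,\quad rm\ge2d.
\end{equation}
\end{lem}

\begin{proof}
Put $J=\sum_{i\ge2}\deg_{1/s}(\varphi_1-\varphi_i)$, so that $J\ge1$ if $d>1$. Let $v_i$ be the valuation of the $i$th component of $\{s=0\}$. For $\lambda$ algebraic over $\C((s))$ we have $v_i(\zeta-\lambda)=\min(1,\ord_s(\varphi_i-\lambda))$. Comparing with the root nearest to $\lambda$ gives $\sum_iv_i(\zeta-\lambda)\le1-J$.

Take a homogeneous $Q\in A$ of negative weight. Let $D\ge1$ be its degree in $\zeta$, and let $Q_0\in\C[f^{\pm1},g^{\pm1}]$ be its leading coefficient. Factoring $Q$ and using $v_i(Q)\ge0$, we get $\ord_fQ_0\ge D(J-1)/d$. Likewise $\ord_gQ_0\ge D(J'-1)/d'$. Since $Q_0$ has negative weight,
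$$m(J-1)/d+n(J'-1)/d'<0 .$$
So $d=1$ or $d'=1$, say $d'=1$. Then $J'=0$, we can arrange $\psi=0$, and
\begin{equation}\label{ineq}
m(J-1)<nd .
\end{equation}
Now $A[1/f]=\C[f^{\pm1},g,h]$ with $h=\zeta/g$.

Remove from $\varphi$ all negative integral powers of $p$; this does not change $\psi$. Suppose that $\varphi$ is not constant. Its leading exponent is then $-r/e$ with $\gcd(r,e)=1$, $e\ge2$ and $e\mid d\mid n$. In particular $rm\ne e$.

The element $g_1=f^{nr/e}h$ lies in $A$ and has weight $n(rm-e)/e$. It is not constant on $\{f=0\}$. So the homogeneous locally nilpotent derivation $f^l\p/\p g$, $l\gg0$, has kernel $\C[f,g_1]$. By our assumptions $g_1$ has weight at least $n$, that is, $rm\ge2e$.

If $d>e$, then $J-1\ge(d-d/e)\,nr/e$. Now \eqref{ineq} gives $rm<e^2/(e-1)\le2e$, a contradiction. So $d=e$.
\end{proof}

\begin{prop}\label{ell}
Case \eqref{phi} does not occur.
\end{prop}

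\begin{proof}
We construct a degeneration as in \ref{cone} whose special fiber is not terminal. Put $k=n/d$.

\smallskip
\emph{Step 1. A Rees algebra.}
Define a second grading of $\C[f^{\pm1},g,h]$ by choosing integers with
$$n\deg f-m\deg g=-d,\qquad\deg g+\deg h=r .$$
Thus $\deg p=-d$ and $\deg\zeta=r$. Taking top degrees filters $A$, and we put
$$R=\bigoplus_{l\in\Z}\{Q\in A:\deg Q\le l\}\,c^l\subseteq A[c^{\pm1}].$$
The torus $\T=(\C^*)^2$ acts on $R$ by weight and degree. We keep the letters $f,g,h,\zeta,p$ for the homogenized elements $fc^{\deg f}$, and so on. The $\varphi_i$ become the conjugates of $\sum b_jc^{r-j}p^{-j/d}$. With $z=f^{rk}\zeta$ we have
\begin{align*}
R[1/f]&=\C[f^{\pm1},g,h,c],\\
R[1/g]&=\C[f,g^{\pm1},z,U,c]\Big/\Big(f^{rk+1}U-\prod_i(z-f^{rk}\varphi_i)\Big).
\end{align*}
Indeed, modulo $f$ the product is $z^d-b_r^dg^{mr}$, which has simple roots. So the second ring is smooth over $\C[c]$ with irreducible fibers, and for $c\ne0$ it reproduces the charts of \ref{charts}.

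Let $\cX^+$ be the union of these two affine varieties. Then $R=\Gamma(\cX^+,\cO_{\cX^+})$, the map $c:\cX^+\to\A^1$ is smooth, and $\omega$ extends to a relative volume form of weight $0$ and degree $r$.

Let $\Gamma\subseteq\cX^+\cap\{c=0\}$ be the closure of the $\T$-orbit $\{\zeta=b_rp^{-r/d}\}$. It contains the two curves $\{g=h=0\}$ and $\{f=U=0\}$, and $\Gamma/\C^*$ is a complete curve. Here and below $\C^*$ acts by weight. Put $\cX^\circ=\cX^+\setminus\Gamma$. The action of $\C^*$ on $\cX^\circ\cap\{c=0\}$ is free.

\smallskip
\emph{Step 2. A completion of $V$.}
After setting $f=1$, the remaining group acts on $(g,h,c)$ with the positive weights $(d/m,\,r-d/m,\,1)$. The quotient of the complement of the origin is a finite quotient $\PP$ of a weighted projective plane. The set $\Gamma$ maps to a smooth point of $\PP$. Local coordinates at this point are $cp^{1/d}$ and $p^{r/d}(\zeta-\varphi)$. In the chart of \ref{charts} they become
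$$cs^k\quad\text{and}\quad\eta s^{rk+1}.$$
Hence the geometric quotient $\bV=\cX^\circ/\T$ exists, and it is the weighted blowup of $\PP$ at this point with weights $(k,rk+1)$.

So $\bV$ is a projective surface with cyclic quotient singularities. It is the union of $V$ and the irreducible curve $F=\{c=0\}$, which is ample because $V$ is affine. Over three points of $F$ the stabilizer in $\T$ is nontrivial. The orders are
$$d,\qquad rm-d,\qquad rk+1,$$
all at least $2$. The form $\frac{dp}p\wedge d\zeta$ shows that $K_\bV=-(r+1)F$. Thus $\bV$ is a log del Pezzo surface.

The ring $R$ is factorial with constant units, and $\T$ acts freely on $\cX^\circ$ in codimension $1$. So $R$ is the Cox ring of $\bV$, and $\cX^\circ$ is its characteristic space \cite[\S1.6]{ADHL}. By \cite[Theorem 1.1]{GOST}, the Cox ring of a $\Q$-factorial variety of Fano type is finitely generated and has log terminal singularities. Hence $\cX=\Spec R$ has rational singularities, and so does $\cX\quot\C^*$ by Boutot's theorem. Consequently
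$$X_0=\Spec R/(c)\qquad\text{and}\qquad V_0=X_0\quot\C^*$$
are Cohen--Macaulay. As a Cox ring, $R$ has a positive grading obtained by combining weight and degree. In this grading $\omega$ has degree $r$ times that of $c$.

\smallskip
\emph{Step 3. An involution.}
Since $F$ is ample, $V_0$ is a cone, and the preimage in $X_0$ of the complement of its vertex is $\cX^\circ\cap X_0$. So $V_0$ is smooth off the vertex, hence normal. It carries a nowhere vanishing $2$-form of degree $r>0$. It is therefore rational and Gorenstein \cite{Fl}, that is, Du Val. It has three exceptional orbits, so it is of type $D$ or $E$.

Thus the graded ring $\C[V_0]=\operatorname{gr}A_0$ is free of rank $2$ over a graded polynomial ring in two variables. Lifting generators, we see that $V$ is a double cover of $\A^2$, and that the covering involution preserves the filtration. So the involution extends to $\bV$. It acts as $-1$ on the class group of $V$, because all divisors on $\A^2$ are principal. It therefore lifts to an automorphism $\iota$ of the Cox ring $R$ that changes the sign of the weights and multiplies $c$ by a constant.

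\smallskip
\emph{Step 4. The singularity of $X_0$ is isolated.}
Let $W\subseteq X_0$ be the open set on which some element of positive weight is nonzero. Its quotient $W/\C^*=\Proj\bigoplus_{l\ge0}(R/(c))_l$, where $l$ is the weight, is projective and birational over $V_0$. It contains $V^+=(\cX^+\cap X_0)/\C^*$ as an open subset, and its part over the complement of the vertex lies in $V^+$. The fiber over the vertex is connected, and it meets $V^+$ in the complete curve $\Gamma/\C^*$. So this curve is the whole fiber, and $W=\cX^+\cap X_0$.

At a point of $X_0$ outside $W\cup\iota(W)$, all elements of nonzero weight vanish. Such a point is not in $\cX^\circ$, so it lies over the vertex of $V_0$, and hence it is the vertex of $\cX$. Thus $c$ is smooth on $\cX\setminus\{0\}$, and $X_0$ is normal. The relative volume form extends without zeros across the complement of $\cX^+$, which has codimension at least $2$.

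\smallskip
\emph{Step 5. Conclusion.}
By Proposition \ref{Z}(b), $X_0$ is a terminal Gorenstein threefold singularity. By Reid's theorem \cite{Re} it is an isolated hypersurface singularity. The function $c$ is a quasihomogeneous smoothing of it with Milnor fiber $X$, so the Milnor number is $b_3(X)=1$. Hence $X_0$ is an ordinary double point, and in $\T$-homogeneous coordinates it is the cone $x_1x_4=x_2x_3$. Then $V_0=X_0\quot\C^*$ is toric, which contradicts Step 3.
\end{proof}

\section{Applications}

\subsection{$\C^*$-actions}

\begin{proof}[Proof of Theorem \ref{main}]
An action with a fixed point is linearizable by Lemma \ref{pres} and Theorem \ref{fixed}. An action without fixed points is linearizable by Proposition \ref{hyp}, or else by Lemma \ref{normal}, Proposition \ref{ell} and Lemma \ref{const}. The listed actions are pairwise non-conjugate. Indeed, $b=0$ exactly when there is a fixed point, and otherwise $a$ and $b$ are determined by the orders of the isotropy groups.
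\end{proof}

\begin{proof}[Proof of Corollary \ref{susp}]
Suppose that $\{xy=f\}\cong X$. Then $f$ is not constant, so the action $(\lambda x,\lambda^{-1}y,z,w)$ has a fixed point. Its ring of invariants is $\C[z,w]$, and Theorem \ref{fixed} applies. The converse is clear.
\end{proof}

\subsection{Connected reductive groups}

\begin{lem}\label{tori}
Every torus $\T\subseteq\Aut(X)$ of dimension at least $2$ is conjugate to the diagonal torus of $\SO_4(\C)$.
\end{lem}

\begin{proof}
As $X$ is not toric, $\dim\T=2$. The torus has no fixed point, since otherwise some one-dimensional subtorus would have tangent weights other than $1,-1,0$ there. So a general subtorus $G\cong\C^*$ has no fixed point either. By Theorem \ref{main} we may assume that $G$ acts linearly, with $b>0$. Then
$$V=X/G=\{uv=z^b(z-1)^a\}.$$
This is a non-toric Gizatullin $\C^*$-surface whose DPD presentation $(0,-b[0]-a[1])$ consists of integral divisors. By \cite[Theorem 0.2]{FKZ1}, the $\C^*$-action on such a surface is unique up to conjugation and inversion. So $\T/G$ is conjugate to the standard torus in $\Aut(V)$.

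Since $A$ is the Cox ring of $V$, every automorphism of $V$ lifts to an automorphism of $X$ normalizing $G$. An automorphism of $X$ that commutes with $G$ and induces the identity on $V$ lies in $G$, because the units are constant. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Let $H\subseteq\Aut(X)$ be connected and reductive. By the above we may assume that $H$ is not a torus.

Suppose first that $X\quot H$ is a point. By Luna's slice theorem \cite{Lu}, $X$ is a vector bundle over the closed orbit. This orbit is the complexification of a compact homogeneous manifold that is homotopy equivalent to $S^3$. So it has dimension $3$ and equals $X$. A compact connected group acting transitively and effectively on a homotopy $3$-sphere is one of $\mathrm{SU}(2)$, $\mathrm U(2)$, $\SO(4)$, acting linearly on $S^3$. Complexifying gives the assertion.

Now let $\dim X\quot H\ge1$. Choose a subgroup $S\subseteq H$ with Lie algebra $\mathfrak{sl}_2$ and a maximal torus $T\subseteq S$. The $S$-orbits have dimension $0$ or $2$, and $X\quot S\cong\A^1$. The closed orbits are exactly those that meet $X^T$. By Lemma \ref{pres}, $C=X^T\cong\C^*$. The quotient of $C$ by the Weyl group maps bijectively onto $\A^1$. So the Weyl group acts as $\tau\mapsto\tau^{-1}$ in a suitable coordinate $\tau$ on $C$, and $h=\tau+\tau^{-1}$ is a coordinate on $X\quot S$.

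If $H$ had rank $2$, a maximal torus containing $T$ would act transitively on $C$, by Lemma \ref{tori}. This is impossible because $C$ maps onto $X\quot H$. Hence $H=S$.

The surface $\{x=0\}$ of Lemma \ref{pres} is stable under a Borel subgroup containing $T$. So $x$ is a highest weight vector. Its weight is a root, because the general orbit is $S/T$. Thus $x$ is a coordinate of an equivariant map $\mu:X\to\mathfrak{sl}_2$, and $dx\ne0$ along $C$. In particular $\mu$ vanishes on no closed two-dimensional orbit, and $\mu$ is \'etale at the fixed points of $S$.

On $C$ the map $\mu$ takes values in the Cartan subalgebra and is odd under the Weyl group. So it vanishes at $\tau=\pm1$, which are therefore fixed points of $S$. These zeros are simple and there are no others, so $\mu|_C$ is a constant multiple of $\tau-\tau^{-1}$. After rescaling $\mu$, the pair $(\mu,h)$ maps $X$ to the smooth quadric $\{\det\mu=h^2-4\}$. This map is bijective on the fibers $S/T$ over $h\ne\pm2$. By Luna's theorem it is also bijective on the two remaining fibers. Hence it is an isomorphism, and the action is linear.
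\end{proof}

\end{document}
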